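\documentclass[a4paper,11pt]{article}

\usepackage{amssymb, amsmath, amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thma}{Theorem}
\newtheorem*{coro}{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{rem}{Remark}

\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\hyp}{\mathbf{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Hm}{\operatorname{H}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Vol}{\operatorname{Vol}}
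\newcommand{\CS}{\operatorname{CS}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\erfc}{\operatorname{erfc}}

\title{Isospectral hyperbolic $3$-manifolds are scissors congruent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that if two closed, oriented, hyperbolic $3$-manifolds have the same Laplace spectrum on functions, then one of them can be cut into finitely many geodesic polyhedra that reassemble into the other. For manifolds of finite volume, we show that the scissors congruence class is determined by the Laplace and scattering data, by the real length spectrum, and by the moduli of the higher-dimensional Reidemeister torsion invariants of Menal-Ferrer and Porti. No hypothesis on the trace field is needed. The proof recovers the reductions of the fundamental class at certain inert primes from eta invariants of congruence covers, and concludes with a local-global principle for $K_3$.
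\end{abstract}

\section{Introduction}

Let $M=\Gamma\backslash\hyp^3$ be an oriented hyperbolic $3$-manifold of finite volume. Composing its holonomy with the irreducible representations of $\SL(2,\C)$ gives a sequence of Reidemeister torsions. P.\;Menal-Ferrer and J.\;Porti defined in \cite{MP} normalized versions $\cT_n(M)$ of them, and extended to cusped manifolds a formula of W.\;M\"uller \cite{Mul}:
\[
\lim_{k\to\infty}\frac{\log|\cT_{2k+1}(M)|}{(2k+1)^2}=-\frac{\Vol M}{4\pi}.
\]
They also showed that the sequence $\{|\cT_{2k+1}(M)|\}$ determines the complex-length spectrum of $M$ up to complex conjugation. Thus asking what the torsions know about the shape of $M$ amounts to asking what the spectrum knows about it.

The isometry class is not determined, as the constructions of M.-F.\;Vign\'eras \cite{Vig} and T.\;Sunada \cite{Sun} show; see \cite{GR} for cusped examples. A.\;Reid asked whether the commensurability class is. This is known for arithmetic manifolds \cite{Reid,CHLR,PR}, and there are sharper results for some congruence manifolds \cite{KM}. On the other hand, D.\;Futer and C.\;Millichap \cite{FM} found incommensurable manifolds whose length spectra agree up to an arbitrarily large length.

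Commensurable manifolds of equal volume are \emph{scissors congruent}: they define the same element of the group $\cP(\hyp^3)$ of hyperbolic polyhedra modulo cutting and pasting. Our main result is that this consequence of a positive answer to Reid's question always holds, and that the scalar Laplacian is enough to see it.

\begin{thma}
Let $M_1$ and $M_2$ be oriented, complete, hyperbolic $3$-manifolds of finite volume. Assume that one of the following conditions holds:
\begin{enumerate}
\item[(a)] Their Laplacians on functions have the same eigenvalues, with multiplicities, and, in the cusped case, the same scattering determinant.
\item[(b)] Their prime closed geodesics have the same real lengths, with multiplicities.
\item[(c)] $|\cT_{2k+1}(M_1)|=|\cT_{2k+1}(M_2)|$ for all large $k$.
\end{enumerate}
Then $[M_1]=[M_2]$ in $\cP(\hyp^3)$. In particular, if the manifolds are closed, then $M_1$ can be cut into finitely many geodesic polyhedra that reassemble into $M_2$.
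\end{thma}

A manifold has zero Dehn invariant, and it is conjectured that volume and Dehn invariant classify hyperbolic polyhedra up to scissors congruence. This conjecture, the hyperbolic form of Hilbert's third problem, would imply the theorem. It is a statement about linear relations among values of the dilogarithm, and it contains Milnor's conjecture on the Lobachevsky function, see \cite{Neu}. Our proof is unconditional. It does not settle Reid's question itself.

The class $[M]$ is the anti-invariant part, under complex conjugation, of the Bloch invariant $\beta(M)$ of W.\;Neumann and J.\;Yang \cite{NY99}. For many trace fields we can recover the whole of $\beta(M)$, and with it the Chern--Simons invariant modulo $\pi^2\Q$.

\begin{coro}
Let $M_1$ and $M_2$ be as in the theorem, and let $k\subset\C$ be the invariant trace field of $M_1$. Assume that $k\cap\R$ is totally real (for instance, that $k$ has prime degree). Then, after possibly reversing the orientation of $M_2$,
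\[
\beta(M_1)=\beta(M_2)\quad\text{and}\quad \CS(M_1)\equiv\CS(M_2)\pmod{\pi^2\Q}.
\]
\end{coro}

Let us explain our approach. The holonomy of $M$ has algebraic entries, so it can be reduced modulo a prime $\fq$. If $M$ is closed, this yields a class in $\Hm_3(\PSL(2,\F_q))$, where $\F_q$ is the residue field. Such classes can be detected by the twisted eta invariants of Atiyah, Patodi and Singer \cite{APS}. By work of J.\;Millson \cite{Mil} and of H.\;Moscovici and R.\;Stanton \cite{MS}, these are in turn computed from sums of the form
\begin{equation}\label{eq:intro}
\sum_\gamma f(\gamma)\,\sin\theta(\gamma)\;\frac{\ell_0(\gamma)}{\cosh\ell(\gamma)-\cos\theta(\gamma)}\;\ell(\gamma)\,e^{-\ell(\gamma)^2/4t}.
\end{equation}
Here $\ell(\gamma)+i\theta(\gamma)$ is the complex length of the closed geodesic $\gamma$, $\ell_0(\gamma)$ is its primitive length, and $f$ is a virtual character of $\PSL(2,\F_q)$.

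The main difficulty is that the scalar spectrum does not provide the angles $\theta(\gamma)$. It only gives the sum of the weights $\ell_0/(\cosh\ell-\cos\theta)$ over all the geodesics of a given length. P.\;Doyle and J.\,P.\;Rossetti stress this point in \cite{DR}, and A.\;Bartel and A.\;Page \cite{BP} have found hyperbolic $3$-orbifolds that are isospectral on functions but not on $1$-forms.

We get around this by the choice of $\fq$ and $f$. A Galois argument shows that $\ell(\gamma)$ determines $\pm\theta(\gamma)$ unless the field generated by an eigenvalue of $\gamma$ is stable under complex conjugation. We take $\fq$ to have complex conjugation as its Frobenius element. Then none of the troublesome geodesics reduces to a regular element of a non-split torus, and we take $f$ supported on such elements. We also arrange that $f$ changes sign under the Frobenius, just as $\sin\theta$ does under conjugation. With these choices, the sum \eqref{eq:intro} depends only on the scalar spectrum. Such primes cannot see all of the Bloch invariant, but we prove in Section~\ref{sec:K3} that they see its anti-invariant part, which is exactly the scissors congruence class.

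For cusped manifolds we follow the strategy of \cite{MP} and approximate by Dehn fillings. Eta invariants are sensitive to small eigenvalues, which accumulate along the fillings. We show in Section~\ref{sec:filling} that they do not accumulate in the part of the spectrum seen by $f$.

\begin{rem}
Galois conjugates of lengths are central to \cite{CHLR} and \cite{PR}. Eta invariants were used to identify elements of $K_3$ by J.\;Jones and B.\;Westbury \cite{JW}. The idea of detecting $K_3$ of a number field at primes of norm $-1$ modulo $n$ appears in the work of F.\;Calegari, S.\;Garoufalidis and D.\;Zagier \cite{CGZ}; Proposition~\ref{prop:localglobal} is a variant of it for inert primes.
\end{rem}

\section{Scissors congruence and fundamental classes}\label{sec:classes}

In this section we recall the homological description of scissors congruence, and we attach to a manifold a homology class that can be reduced modulo primes. All hyperbolic manifolds will be oriented, complete and of finite volume. Groups are regarded as discrete, and homology has integer coefficients.

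\subsection{The Bloch invariant}

The pre-Bloch group $\cP(\C)$ is generated by symbols $[z]$, with $z\in\C\setminus\{0,1\}$, subject to the five-term relation. The cross-ratio defines a homomorphism
\[
\Hm_3(\PSL(2,\C),\C P^1)\to\cP(\C),
\]
and the Bloch invariant $\beta(M)$ is the image of the fundamental class of $M$ relative to its cusps, see \cite[\S\S3--4]{NY99}. We need the following facts, due to Dupont, Sah and Suslin \cite{DS,Sah,Sus}; see also \cite[\S\S1--2]{Neu}.

\begin{theorem}\label{thm:facts}
The following assertions hold:
\begin{enumerate}
\item The group $\cP(\C)$ is a $\Q$-vector space.
\item The group $\cP(\hyp^3)$ is the quotient of $\cP(\C)$ by the relations $[z]+[\bar z]=0$, and $\beta(M)$ projects to $[M]$.
\item The stabilization map $\Hm_3(\SL(2,\C))\to\Hm_3(\SL(\C))$ is injective.
\end{enumerate}
\end{theorem}

By Zylev's theorem, two compact polyhedra with the same class in $\cP(\hyp^3)$ can be cut into pairwise congruent pieces. For a cusped manifold, $[M]$ is defined by a decomposition into ideal polyhedra.

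\subsection{An absolute fundamental class}\label{sec:setup}

From now on we fix two hyperbolic $3$-manifolds $M_1$ and $M_2$, and $M$ denotes either of them. Lift its holonomy to get a group $\Gamma\subset\SL(2,\C)$. After conjugation, both groups lie in $\SL(2,L)$ for a finite Galois extension $L\subset\C$ of $\Q$, which is necessarily non-real, see \cite[Ch.~3]{MR}. We also fix a prime
\[
p>5,\qquad p\equiv1\pmod 4,\qquad p\text{ unramified in }L.
\]

Let $T_j$ be the cusp tori of $M$, and $\Lambda_j\subset\Gamma$ the corresponding peripheral subgroups. Choose $g_j\in\SL(2,L)$ such that $g_j^{-1}\Lambda_jg_j$ acts on $\C$ as a lattice of translations $\Z\omega_j+\Z\omega_j'$. Put $\cO=\cO_L[1/d]$, where $d$ is a multiple of $30p$ and of the discriminant of $L$. We take $d$ divisible enough so that, for both manifolds, $\Gamma$ and the $g_j$ lie in $\SL(2,\cO)$, and the nonzero numbers
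\begin{equation}\label{eq:area}
\omega_j\overline{\omega_j'}-\overline{\omega_j}\,\omega_j'
\end{equation}
are units of $\cO$. Complex conjugation is an automorphism of $\cO$.

Let $P_j\subset\SL(2,\cO)$ be the group generated by $\Lambda_j$ and $e_j=g_j\operatorname{diag}(2,\frac12)g_j^{-1}$. It fixes the same point of $\C P^1$ as $\Lambda_j$. The relative fundamental class of $M$ defines an element
\[
[M,\partial]\in\Hm_3(\SL(2,\cO),\{P_j\}),
\]
where the homology is that of the mapping cone of $\bigsqcup_j BP_j\to B\SL(2,\cO)$.

\begin{lemma}\label{lem:alpha}
The class $60\,[M,\partial]$ is the image of a class $\alpha(M)\in\Hm_3(\SL(2,\cO))$. The image of $\alpha(M)$ in $\cP(\C)$ is $60\,\beta(M)$.
\end{lemma}

\begin{proof}
Write $\Lambda_j$ additively. The subgroup $2\Lambda_j$ is unipotent, and conjugation by $e_j$ acts on it as multiplication by $4$. Inner automorphisms act trivially on homology, so the fundamental classes of $2\Lambda_j$ and $8\Lambda_j$ agree in $\Hm_2(P_j)$. That is, $4[T_j]=64[T_j]$. Hence $60\,[M,\partial]$ has zero boundary, and it lifts. The second assertion follows from the description of $\beta(M)$ given above.
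\end{proof}

We fix such a class $\alpha(M)$ for each of the two manifolds.

\section{Chiral geodesics}\label{sec:chiral}

Our goal here is to exhibit sums of the form \eqref{eq:intro} that take the same value on $M_1$ and $M_2$. By \cite[\S8]{MP}, condition (c) of the introduction implies condition (b). So we assume for the rest of the paper that (a) or (b) holds.

\subsection{Lengths that determine the angle}

Let $\cC(M)$ be the set of oriented closed geodesics of $M$, prime or not, identified with the set of loxodromic conjugacy classes of $\Gamma$. The eigenvalues of $\gamma\in\cC(M)$ are $z^{\pm1}$, where $z=\pm e^{(\ell(\gamma)+i\theta(\gamma))/2}$. For $\ell>0$ we put
\[
D_M(\ell)=\sum_{\substack{\gamma\in\cC(M)\\ \ell(\gamma)=\ell}}\frac{\ell_0(\gamma)}{\cosh\ell-\cos\theta(\gamma)}.
\]

Let $\mathcal E$ be the set of all $z\in\C$ with $|z|>1$ and $z+z^{-1}\in L$. It contains one eigenvalue of each closed geodesic of $M_1$ or $M_2$.

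\begin{definition}
An element $z\in\mathcal E$ is \emph{chiral} if $L(z)\neq L(\bar z)$. In that case we also say that the length $2\log|z|$ is chiral.
\end{definition}

\begin{lemma}\label{lem:chiral}
Let $z,w\in\mathcal E$, with $z$ chiral and $|w|=|z|$. Then $w\in\{\pm z,\pm\bar z\}$.
\end{lemma}

\begin{proof}
The fields $L(z)$ and $L(\bar z)$ are complex conjugate and distinct, so both are quadratic over $L$. Hence there is $s\in\Gal(\overline\Q/L)$ with $s(z)=z$ and $s(\bar z)=\bar z^{-1}$. Applying $s$ to the equation $z\bar z=w\bar w$, we get
\[
z/\bar z=w^{\pm1}\,\bar w^{\pm1}.
\]
The left hand side has modulus one and $|w|>1$, so the two signs are opposite. After possibly replacing $w$ by $\bar w$, we have $z/\bar z=w/\bar w$. Multiplying by $z\bar z=w\bar w$ gives $z^2=w^2$.
\end{proof}

\begin{corollary}\label{cor:D}
For every chiral length $\ell$ we have $D_{M_1}(\ell)=D_{M_2}(\ell)$.
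\end{corollary}

\begin{proof}
Assume (a), and regard the Selberg trace formula \cite[Thm.~6.5.1]{EGM} as an identity between distributions in the length variable. On $(0,\infty)$, the loxodromic term is a nonzero constant times $\sum_\ell D_M(\ell)\delta_\ell$. Apart from this term and those given by the eigenvalues and the scattering determinant, every term is a smooth function on $(0,\infty)$. Hence $D_{M_1}=D_{M_2}$.

Assume (b). By Lemma~\ref{lem:chiral}, $\cos\theta(\gamma)$ takes a single value on the geodesics of length $\ell$ of both manifolds. The sum of the $\ell_0(\gamma)$ over these geodesics is determined by the prime length spectrum.
\end{proof}

\subsection{Admissible primes}

\begin{definition}
A maximal ideal $\fq$ of $\cO$, lying over a rational prime $r$, is \emph{admissible} if $r^2\equiv-1\pmod p$ and
\[
\bar x\equiv x^r\pmod\fq,\quad\text{for all }x\in\cO.
\]
\end{definition}

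Since $p$ is unramified in $L$, the fields $L$ and $\Q(\mu_{p^\infty})$ are linearly disjoint. So there are infinitely many admissible primes, by Chebotarev's theorem. Fix one of them. Its residue field is $\F_q$, with $q=r^2$.

\begin{lemma}\label{lem:inert}
Let $z\in\mathcal E$, with $a=z+z^{-1}\in\cO$. If $a^2-4$ is not a square modulo $\fq$, then $z$ is chiral.
\end{lemma}

\begin{proof}
Put $b=a^2-4$, which is nonzero modulo $\fq$. If $z$ is not chiral, then $b\bar b=v^2$ for some $v\in\cO$. As $b\bar b>0$, the number $v$ is real, so $v^r\equiv v\pmod\fq$. Therefore
\[
b^{(q-1)/2}=(b^{1+r})^{(r-1)/2}\equiv v^{r-1}\equiv1\pmod\fq,
\]
and $b$ is a square modulo $\fq$.
\end{proof}

Let $G=\PSL(2,\F_q)$, and let $n$ be the largest power of $p$ dividing $q+1$. Thus $n>1$ and $r^2\equiv-1\pmod n$. As $p$ does not divide $q(q-1)$, a Sylow $p$-subgroup $C$ of $G$ is cyclic of order $n$ and lies in a non-split torus. Choose a faithful character $\chi\colon C\to\C^*$, and consider the virtual character
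\[
f=\Ind_C^G\chi-\Ind_C^G\chi^r.
\]

\begin{lemma}\label{lem:f}
There is an even function $F\colon\F_q\to\R$ such that $f(g)=F(\tr g)$ for all $g\in G$. Moreover:
\begin{enumerate}
\item If $F(a)\neq0$, then $a^2-4$ is not a square in $\F_q$.
\item $F(a^r)=-F(a)$ for all $a\in\F_q$.
\item The function $f$ is orthogonal to every irreducible representation of $G$ that has a nonzero vector fixed by a Sylow $r$-subgroup.
\end{enumerate}
\end{lemma}

\begin{proof}
Identify $C$ with $\mu_n\subset\F_{q^2}^*$ by means of an eigenvalue. The function $f$ vanishes at the identity and outside the conjugates of $C$. For $\zeta\in\mu_n\setminus\{1\}$, the elements of trace $\pm(\zeta+\zeta^{-1})$ form a single conjugacy class of $G$. This class meets $C$ in $\{\zeta,\zeta^{-1}\}$, and its centralizer has order $(q+1)/2$. So $f=F\circ\tr$, where
\[
F\big(\pm(\zeta+\zeta^{-1})\big)=\frac{q+1}{2n}\Big(\chi(\zeta)+\chi(\zeta)^{-1}-\chi(\zeta)^r-\chi(\zeta)^{-r}\Big),
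\]
and $F$ vanishes elsewhere. The first assertion holds because $\zeta\notin\F_q$. For the second one, replace $\zeta$ by $\zeta^r$ and use that $r^2\equiv-1\pmod n$.

The representations in the third assertion are the constituents of the principal series. Their characters are constant on $C\setminus\{1\}$, with value $1$, $-1$ or $0$, see \cite[\S5.2]{FH}. Hence they contain all the nontrivial characters of $C$ with the same multiplicity, and Frobenius reciprocity gives the result.
\end{proof}

\subsection{A spectral invariant}

We regard $f$ as a class function on $\Gamma$ through the reduction map $\Gamma\to G$. For $t>0$, define
\begin{equation}\label{eq:h}
h_M(t)=c_0\,t^{-3/2}\sum_{\gamma\in\cC(M)}f(\gamma)\,\frac{\ell_0(\gamma)\,\ell(\gamma)\sin\theta(\gamma)}{\cosh\ell(\gamma)-\cos\theta(\gamma)}\,e^{-\ell(\gamma)^2/4t},
\end{equation}
where $c_0$ is the universal constant of Theorem~\ref{thm:millson} below. The series converges absolutely, as the number of closed geodesics of length at most $\ell$ is $O(e^{2\ell})$.

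\begin{proposition}\label{prop:h}
For every admissible prime, $h_{M_1}=h_{M_2}$.
\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:inert} and~\ref{lem:f}, only geodesics with a chiral eigenvalue $z$ contribute to \eqref{eq:h}. For such a geodesic,
\[
f(\gamma)\sin\theta(\gamma)=F(z+z^{-1}\bmod\fq)\,\sin(2\arg z).
\]
Neither factor changes if $z$ is replaced by $-z$, and both factors change sign if $z$ is replaced by $\bar z$. By Lemma~\ref{lem:chiral}, the product therefore takes a single value $\psi(\ell)$ on all the geodesics of $M_1$ and $M_2$ of a given chiral length $\ell$. Thus
\[
h_M(t)=c_0\,t^{-3/2}\sum_{\ell\text{ chiral}}\psi(\ell)\,\ell\,D_M(\ell)\,e^{-\ell^2/4t},
\]
and we conclude by Corollary~\ref{cor:D}.
\end{proof}

\section{Eta invariants}\label{sec:eta}

In this section and the next one we show that $h_M$ determines the $p$-part of the reduction of $\alpha(M)$. More precisely, we prove the following result.

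\begin{theorem}\label{thm:reduction}
For every admissible prime, $\alpha(M_1)$ and $\alpha(M_2)$ have the same image in $\Hm_3(G)\otimes\Z_p$.
\end{theorem}

The closed case is treated here, and the general case in Section~\ref{sec:filling}.

\subsection{Millson's formula}

Let $X$ be a closed oriented Riemannian $3$-manifold, possibly disconnected, with a map to $BC$. A character $\lambda$ of $C$ defines a flat line bundle on $X$. Let $\{\nu_i\}$ be the eigenvalues of the operator $*d$ on coexact $1$-forms with values in this bundle, and put
\[
\Theta(X,\lambda;t)=\sum_i\nu_i\,e^{-t\nu_i^2}.
\]
The eta invariant $\eta(X,\lambda)$ is the value at $s=0$ of the analytic continuation of $\sum_i\operatorname{sgn}(\nu_i)|\nu_i|^{-s}$. Up to a universal sign, it is the eta invariant of the twisted odd signature operator.

The next formula is due to Millson \cite{Mil} in the untwisted case, and to Moscovici and Stanton \cite{MS} in general. See \cite{LL} for an account in dimension three.

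\begin{theorem}[Millson, Moscovici--Stanton]\label{thm:millson}
There is a universal constant $c_0$ such that, if $X$ is hyperbolic,
\[
\Theta(X,\lambda;t)=c_0\,t^{-3/2}\sum_{\gamma\in\cC(X)}\lambda(\gamma)\,\frac{\ell_0(\gamma)\,\ell(\gamma)\sin\theta(\gamma)}{\cosh\ell(\gamma)-\cos\theta(\gamma)}\,e^{-\ell(\gamma)^2/4t}.
\]
In particular, $\Theta(X,\lambda;t)$ decays rapidly as $t\to0$, and
\[
\eta(X,\lambda)=\frac1{\sqrt\pi}\int_0^\infty t^{-1/2}\,\Theta(X,\lambda;t)\,dt.
\]
\end{theorem}

\subsection{Detecting the homology class}

\begin{lemma}\label{lem:lens}
There is an injective homomorphism $\Psi\colon\Hm_3(C)\to\R/\Z$ such that, for every $X$ as above,
\[
\Psi([X])=\eta(X,\chi)-\eta(X,\chi^r)\pmod\Z,
\]
where $[X]\in\Hm_3(C)$ is the image of the fundamental class.
\end{lemma}

\begin{proof}
By \cite[Thm.~2.4]{APS}, the right hand side is independent of the metric. If $X$ bounds over $BC$, it is a difference of two twisted signatures, and hence an integer. So it defines a homomorphism on the oriented bordism group $\Omega_3(BC)=\Hm_3(C)\cong\Z/n\Z$.

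Take for $X$ the lens space $L(n,1)$, with its fundamental group identified with $C$ by means of $\chi$. By \cite[Prop.~2.12]{APS},
\[
\Psi([X])=\pm\frac1n\sum_{j=1}^{n-1}\cot^2\Big(\frac{\pi j}n\Big)\big(e^{2\pi ij/n}-e^{2\pi irj/n}\big).
\]
For $0<a<n$ we have the classical identity
\[
\sum_{j=1}^{n-1}\cot^2\Big(\frac{\pi j}n\Big)e^{2\pi iaj/n}=\frac{n^2+2}3-2a(n-a).
\]
Hence $\Psi([X])\equiv\pm2(1-r^2)/n\equiv\pm4/n$ modulo $\Z$. This element has order $n$, so $\Psi$ is injective.
\end{proof}

\subsection{The closed case}

Let $N\to M$ be the principal $G$-bundle defined by $\Gamma\to G$, and put $X=N/C$. Then $X$ is a cover of $M$ of degree $[G:C]$, which is prime to $p$, and it comes with a map to $BC$. The formula for an induced character gives
\begin{equation}\label{eq:induction}
\sum_{\gamma\in\cC(X)}(\chi-\chi^r)(\gamma)\,\ell_0(\gamma)\,\Phi(\gamma)=\sum_{\gamma\in\cC(M)}f(\gamma)\,\ell_0(\gamma)\,\Phi(\gamma)
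\end{equation}
for any function $\Phi$ of the complex length for which the sums converge absolutely. This holds whether or not $M$ is closed.

\begin{proof}[Proof of Theorem~\ref{thm:reduction} for closed manifolds]
By \eqref{eq:induction}, Theorem~\ref{thm:millson} and Lemma~\ref{lem:lens},
\[
\Psi([X])=\frac1{\sqrt\pi}\int_0^\infty t^{-1/2}\,h_M(t)\,dt\pmod\Z.
\]
By Proposition~\ref{prop:h} and the injectivity of $\Psi$, the class $[X]\in\Hm_3(C)$ is the same for $M_1$ and $M_2$. The image of $60[X]$ in $\Hm_3(G)$ is $[G:C]$ times the image of $\alpha(M)$, and $[G:C]$ is a unit of $\Z_p$.
\end{proof}

\section{Passing to the limit along Dehn fillings}\label{sec:filling}

We now extend the preceding argument to cusped manifolds. The admissible prime remains fixed, and we keep the notation $N$ and $X$.

\subsection{Equivariant fillings}

The number \eqref{eq:area} is congruent to $\omega_j\omega_j'^{\,r}-\omega_j^r\omega_j'$ modulo $\fq$, and it is a unit. So $\omega_j$ and $\omega_j'$ reduce to a basis of $\F_q$ over $\F_r$. In other words, $\Lambda_j$ maps onto a Sylow $r$-subgroup of $G$, with kernel $r\Lambda_j$.

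On each cusp choose a sequence of primitive classes $s_{j,k}\in\Lambda_j$ tending to infinity. Let $N_k$ be the closed manifold obtained from $N$ by filling every cusp over $T_j$ along $rs_{j,k}$, which is primitive in $r\Lambda_j$. The action of $G$ extends to $N_k$, and the quotient is an orbifold filling of $M$ with cone angles $2\pi/r$. By Thurston's theorem \cite{Thu}, this orbifold is hyperbolic for large $k$. Thus $N_k$ is hyperbolic, $G$ acts on it by isometries, and $N_k$ converges geometrically to $N$.

Stabilizers of points of $N_k$ are $r$-groups, so $C$ acts freely. Hence $X_k=N_k/C$ is a hyperbolic Dehn filling of $X$, with a map to $BC$. The peripheral subgroups of $X$ have trivial image in $C$, and so have the core geodesics of $X_k$. If $M$ is closed, we simply put $N_k=N$ and $X_k=X$.

\begin{lemma}\label{lem:class}
The classes $60[X_k]$ and $[G:C]\,\alpha(M)$ have the same image in $\Hm_3(G)\otimes\Z_p$.
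\end{lemma}

\begin{proof}
The image $Q_j$ of $P_j$ in $G$ lies in a Borel subgroup, so its order is prime to $p$. Hence the map $\Hm_3(G)\to\Hm_3(G,\{Q_j\})$ becomes injective after tensoring with $\Z_p$, and we may compare the two classes in the relative group. There $\alpha(M)$ becomes $60[M,\partial]$, and the relative fundamental class of $X$ becomes $[G:C][M,\partial]$. Each cusp torus of $X$ is null-homotopic in the corresponding space $BQ_j$, so the solid torus attached to it can be mapped into $BQ_j$. Therefore $[X_k]$ and the relative fundamental class of $X$ have the same image.
\end{proof}

Let us write $h_k(t)=\Theta(X_k,\chi;t)-\Theta(X_k,\chi^r;t)$.

\begin{lemma}\label{lem:conv}
For all $t>0$ we have $h_k(t)\to h_M(t)$. Moreover, there are constants $A,a>0$ such that $|h_k(t)|\le Ae^{-a/t}$ for $0<t\le1$ and $k$ large.
\end{lemma}

\begin{proof}
Compute $h_k$ with Theorem~\ref{thm:millson}. The core geodesics and their multiples do not contribute, since $\chi-\chi^r$ vanishes on them. We use the results of \cite[\S6]{MP} for the other closed geodesics of $X_k$. Their lengths are bounded away from zero, and the number of those of length at most $\ell$ is $O(e^{2\ell})$, uniformly in $k$. If $\ell$ is not a length of $X$ and $k$ is large, the inclusion $X\subset X_k$ matches those of length less than $\ell$ bijectively with the closed geodesics of $X$ of length less than $\ell$, and the complex lengths converge. This bijection preserves $\chi$. The lemma follows from \eqref{eq:induction} and dominated convergence.
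\end{proof}

\subsection{A uniform bound for eigenvalues}

Let $E_k(\nu)$ be the $\nu$-eigenspace of $*d$ on complex coexact $1$-forms on $N_k$. It is a representation of $G$. By Frobenius reciprocity,
\begin{equation}\label{eq:mk}
h_k(t)=\sum_\nu m_k(\nu)\,\nu\,e^{-t\nu^2},\quad\text{where }m_k(\nu)=\langle f,E_k(\nu)\rangle_G\in\Z.
\end{equation}

\begin{proposition}\label{prop:count}
There is a constant $A$ such that, for all $T\ge1$ and all large $k$,
\[
\sum_{|\nu|\le T}|m_k(\nu)|\le AT^6.
\]
\end{proposition}

\begin{proof}
In this proof, implied constants are independent of $k$ and $T$. Let $W$ be the sum of the isotypic components of $\bigoplus_{|\nu|\le T}E_k(\nu)$ that have no nonzero vector fixed by a Sylow $r$-subgroup. By the last assertion of Lemma~\ref{lem:f}, it is enough to show that $\dim W\ll T^6$.

Fix a small Margulis constant. For large $k$, the thin part of $N_k$ is the union of the tubes around the core geodesics. These tubes have radius at least $1$, and their boundary tori converge to cusp sections of $N$. Let $\delta\colon N_k\to[0,\infty)$ be the distance to the thick part. We first claim that
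\begin{equation}\label{eq:weight}
\int_{N_k}e^{2\delta}|u|^2\ll T^2\|u\|^2,\quad\text{for all }u\in W.
\end{equation}

Let $V$ be one of the tubes, of radius $R$. In cylindrical coordinates its metric is
\[
d\rho^2+\sinh^2\!\rho\,d\varphi^2+\cosh^2\!\rho\,ds^2,
\]
and $\delta=R-\rho$. The translations in $(\varphi,s)$ form a torus $\mathbf T$ of isometries of $V$, which acts simply transitively on $\partial V$. The stabilizer of $V$ in $G$ is a Sylow $r$-subgroup, and it acts through $\mathbf T$ because its order is odd. The average of $u$ over this subgroup vanishes, and hence so does its average over $\mathbf T$.

The Killing fields $Y_1=\partial_\varphi/\sinh R$ and $Y_2=\partial_s/\cosh R$ are orthonormal on $\partial V$, a flat torus of bounded diameter. The Poincar\'e inequality on $\mathbf T\cong\partial V$ then gives, on each torus $\Sigma$ where $\rho$ is constant,
\[
\int_\Sigma|u|^2\ll\int_\Sigma|\mathcal L_{Y_1}u|^2+|\mathcal L_{Y_2}u|^2.
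\]
Now $\mathcal L_Yu=\nabla_Yu+u\circ\nabla Y$, and $|Y_i|+|\nabla Y_i|\ll e^{-\delta}$. Hence
\[
\int_\Sigma e^{2\delta}|u|^2\ll\int_\Sigma|\nabla u|^2+|u|^2.
\]
By Bochner's formula, $\|\nabla u\|^2=\langle\Delta u,u\rangle+2\|u\|^2\le(T^2+2)\|u\|^2$. Integrating over $\rho$ and adding the thick part proves \eqref{eq:weight}. As a consequence, for a suitable constant $A'$, every $u\in W$ has at least half of its mass in
\[
\Omega=\{x\in N_k\mid e^{2\delta(x)}\le A'T^2\}.
\]

Next we check that the injectivity radius is $\gg e^{-2\delta}$. Where $\rho\ge1$, the displacement of a power of the core is either bounded below or $\gg e^{-\delta}$ times its displacement on $\partial V$. Where $\rho\le1$, it is at least the length of the core, which is $\operatorname{Area}(\partial V)/(\pi\sinh2R)$.

So each $x\in\Omega$ is the centre of an embedded hyperbolic ball of radius comparable to $T^{-2}$. The elliptic estimate on that ball gives
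\[
|u(x)|^2\ll T^6\big(\|u\|^2+T^{-8}\|\Delta u\|^2\big)\ll T^6\|u\|^2,\quad\text{for all }u\in W.
\]
Since evaluation at $x$ has rank at most $3$, an orthonormal basis $\{u_i\}$ of $W$ satisfies $\sum_i|u_i(x)|^2\ll T^6$ on $\Omega$. Therefore
\[
\tfrac12\dim W\le\int_\Omega\sum_i|u_i|^2\ll T^6\Vol N_k\ll T^6.\qedhere
\]
\end{proof}

\subsection{The limit}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
We write $X_k,h_k,m_k$ for the objects attached to $M_1$, and $X_k',h_k',m_k'$ for those attached to $M_2$. As $\Hm_3(C)$ is finite, we may pass to a subsequence along which $[X_k]$ and $[X_k']$ are constant. By Lemmas~\ref{lem:lens} and~\ref{lem:class}, it is enough to show that a subsequence of
\[
I_k=\frac1{\sqrt\pi}\int_0^\infty t^{-1/2}\big(h_k(t)-h_k'(t)\big)\,dt
\]
converges to an integer, since $I_k\equiv\Psi([X_k]-[X_k'])$ modulo $\Z$.

By Lemma~\ref{lem:conv} and Proposition~\ref{prop:h}, $h_k-h_k'$ tends to zero pointwise, and the part of $I_k$ coming from $0<t\le1$ tends to zero. Consider the integer-valued measures on $[0,\infty)$ given by
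\[
\mu_k=\sum_{\nu>0}\big(m_k(\nu)-m_k(-\nu)-m_k'(\nu)+m_k'(-\nu)\big)\,\delta_\nu.
\]
By \eqref{eq:mk}, we have
\[
h_k(t)-h_k'(t)=\int\nu\,e^{-t\nu^2}\,d\mu_k(\nu),\qquad I_k=\int\erfc(\nu)\,d\mu_k(\nu)+o(1),
\]
where $\erfc$ is the complementary error function.

By Proposition~\ref{prop:count}, the total variation of $\mu_k$ on $[0,T]$ is $O(T^6)$, uniformly in $k$. So a subsequence converges weakly to an integer-valued measure $\mu$ with discrete support in $[0,\infty)$, and we may pass to the limit in both integrals. The first one gives $\int\nu e^{-t\nu^2}d\mu(\nu)=0$ for all $t>0$, so $\mu$ is supported at the origin. The second one then gives $I_k\to\mu(\{0\})\in\Z$.
\end{proof}

\section{A local-global principle for $K_3$}\label{sec:K3}

It remains to see that admissible primes are enough to detect scissors congruence. This is a consequence of the following result, in which the bar denotes the action of complex conjugation.

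\begin{proposition}\label{prop:localglobal}
Let $x\in K_3(\cO)\otimes\Z_p$ satisfy $\bar x=-x$. Assume that the image of $x$ in $K_3(\cO/\fq)\otimes\Z_p$ vanishes for every admissible prime $\fq$. Then $x$ is torsion.
\end{proposition}

We will use the \'etale Chern class of C.\;Soul\'e \cite{Sou79,Sou81}.

\begin{theorem}[Soul\'e]\label{thm:soule}
There is a homomorphism with finite kernel
\[
K_3(\cO)\otimes\Z_p\to\Hm^1_{\text{\rm\'et}}(\operatorname{Spec}\cO,\Z_p(2)).
\]
It commutes with the automorphisms of $\cO$, and it is compatible with the analogous homomorphisms for the residue fields.
\end{theorem}

\begin{proof}[Proof of Proposition~\ref{prop:localglobal}]
Let $\mathcal G$ be the Galois group of the maximal extension of $\Q$ unramified outside $d$ and infinity. Let $\mathcal H\subset\mathcal G_L\subset\mathcal G$ be the subgroups fixing $L(\mu_{p^\infty})$ and $L$ respectively, and let $\varepsilon\colon\mathcal G\to\Z_p^*$ be the cyclotomic character. The Chern class of $x$ is represented by a continuous cocycle
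\[
\xi\colon\mathcal G_L\to\Z_p,\qquad\xi(gg')=\xi(g)+\varepsilon(g)^2\xi(g').
\]
Assume that $x$ is not torsion, so that the class of $\xi$ is not zero.

Let $\iota\in\Z_p$ be a square root of $-1$. We have $\mathcal G_L/\mathcal H=\Z_p^*$, and the central element $\iota$ acts on $\Z_p(2)$ as $-1$. Hence $\Hm^1(\mathcal G_L/\mathcal H,\Z_p(2))=0$, and the restriction of $\xi$ to $\mathcal H$ is a nonzero homomorphism.

Choose $\tau\in\mathcal G$ that acts on $L$ as complex conjugation and satisfies $\varepsilon(\tau)=\iota$. The Chern class of $\bar x$ is represented by $g\mapsto\varepsilon(\tau)^2\xi(\tau^{-1}g\tau)$, and coboundaries vanish on $\mathcal H$. As $\varepsilon(\tau)^2=-1$ and $\bar x=-x$, we get
\[
\xi(\tau^{-1}g\tau)=\xi(g),\quad\text{for all }g\in\mathcal H.
\]
It follows that, for $g\in\mathcal H$,
\[
\xi\big((g\tau)^2\big)=\xi(g)+\xi(\tau g\tau^{-1})+\xi(\tau^2)=2\xi(g)+\xi(\tau^2).
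\]
So, after replacing $\tau$ by a suitable $g\tau$, there is $m\ge1$ with $\xi(\tau^2)\not\equiv0\pmod{p^m}$.

Consider the set of all $\sigma\in\mathcal G$ that act on $L$ as complex conjugation and satisfy
\[
\varepsilon(\sigma)\equiv\iota,\qquad\xi(\sigma^2)\not\equiv0\pmod{p^m}.
\]
It is open and contains $\tau$. By Chebotarev's theorem, it contains a Frobenius element $\sigma$ at some place over a prime $r\nmid d$. Then $r\equiv\iota\pmod{p^m}$, the prime $\fq$ of $\cO$ below that place is admissible, and $\sigma^2$ is a Frobenius element at $\fq$. By hypothesis, $\xi$ is a coboundary on the Galois group of $\cO/\fq$. Thus
\[
\xi(\sigma^2)\in\big(\varepsilon(\sigma^2)^2-1\big)\Z_p=(r^4-1)\Z_p\subset p^m\Z_p,
\]
which is a contradiction.
\end{proof}

\section{Isospectrality and scissors congruence}

We can now prove the two results stated in the introduction. Recall that $M_1$ and $M_2$ satisfy one of the conditions (a), (b) or (c).

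\subsection{The scissors congruence class}

\begin{theorem}\label{thm:main}
The element $\beta(M_1)-\beta(M_2)\in\cP(\C)$ is fixed by complex conjugation, and $[M_1]=[M_2]$ in $\cP(\hyp^3)$.
\end{theorem}

\begin{proof}
Let $y=\alpha(M_1)-\alpha(M_2)\in\Hm_3(\SL(2,\cO))$, and let $\fq$ be admissible. As $p$ is odd, Theorem~\ref{thm:reduction} says that the image of $y$ in $\Hm_3(\SL(2,\F_q))\otimes\Z_p$ is zero. The image of $\bar y$ is obtained from it by applying the Frobenius of $\F_q$, so it is zero as well.

For $R=\cO$ and $R=\F_q$, the group $\SL(R)$ is perfect, and $B\SL(R)^+$ is a simply connected $H$-space. Hence the Hurewicz map $K_3(R)\to\Hm_3(\SL(R))$ is onto, with kernel killed by $2$, cf.~\cite[\S5]{Sus}. Thus $y-\bar y$ defines an element $x\in K_3(\cO)\otimes\Z_p$, which satisfies the hypotheses of Proposition~\ref{prop:localglobal}. So $x$ is torsion. Since $K_3(\cO)$ is finitely generated, the image of $y-\bar y$ in $\Hm_3(\SL(\cO))$ is torsion.

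By Theorem~\ref{thm:facts}, the image of $y-\bar y$ in $\Hm_3(\SL(2,\C))$ is torsion, and its image in $\cP(\C)$ is zero. Putting $b=\beta(M_1)-\beta(M_2)$, Lemma~\ref{lem:alpha} gives $60(b-\bar b)=0$, so $b=\bar b$. Finally, $b=\frac12b+\frac12\bar b$ projects to zero in $\cP(\hyp^3)$.
\end{proof}

\subsection{The Bloch and Chern--Simons invariants}

Let $k_i\subset L$ be the invariant trace field of $M_i$, that is, the field generated by the squares of the traces of its holonomy group $\Gamma_i$.

\begin{lemma}\label{lem:field}
Either $k_2=k_1$ or $k_2=\overline{k_1}$.
\end{lemma}

\begin{proof}
The subgroup $\Gamma'\subset\Gamma_1$ generated by the squares has finite index, and it lies in the group of elements of norm one of a quaternion algebra over $k_1$, see \cite[Ch.~3]{MR}. Let $\mathbf G$ be that group, viewed as a connected algebraic group over $\Q$. Over $\C$ it is a product of copies of $\SL(2,\C)$, one for each embedding of $k_1$. The projections of $\Gamma'$ to the factors are Zariski dense and have pairwise distinct adjoint characters, so $\Gamma'$ is Zariski dense in $\mathbf G$.

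As $k_1$ is not real, its residue field at $\fq$ is $\F_q$ for all but finitely many admissible primes $\fq$. By strong approximation \cite{Wei}, we can choose $\fq$ so that the set
\[
S=\{\gamma\in\Gamma'\mid\tr^2\gamma-4\text{ is not a square modulo }\fq\}
\]
is not empty. This set is a union of cosets of a subgroup of finite index, so it is Zariski dense in $\mathbf G$.

Each $\gamma\in S$ has a chiral eigenvalue, by Lemma~\ref{lem:inert}. By Corollary~\ref{cor:D}, $M_2$ has a closed geodesic of the same length as $\gamma$, and Lemma~\ref{lem:chiral} shows that $\tr^2\gamma\in k_2\cup\overline{k_2}$. The map $\tr^2$ from $\mathbf G$ to the $\Q$-vector space $k_1$ is dominant. So $\tr^2(S)$ is not contained in a union of two proper subspaces, and $k_1$ is contained in $k_2$ or in $\overline{k_2}$. By symmetry, the two fields have the same degree.
\end{proof}

\begin{corollary}
Assume that $k_1\cap\R$ is totally real. Then, after possibly reversing the orientation of $M_2$, we have $\beta(M_1)=\beta(M_2)$ and $\CS(M_1)\equiv\CS(M_2)$ modulo $\pi^2\Q$.
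\end{corollary}

\begin{proof}
Reversing the orientation conjugates the holonomy, so by Lemma~\ref{lem:field} we may assume that $k_1=k_2=k$. Then $b=\beta(M_1)-\beta(M_2)$ lies in $\cB(k)\otimes\Q$, where $\cB$ denotes the Bloch group, by \cite[Thm.~1.2]{NY99}. The rational Bloch group of a number field embeds in $\cP(\C)$ and satisfies Galois descent \cite{NY95}. The element $b$ is fixed by $\Gal(L/k)$ and, by Theorem~\ref{thm:main}, by complex conjugation. Hence $b\in\cB(k\cap\R)\otimes\Q$, and this space is zero by Borel's theorem. The Bloch invariant determines $\CS$ modulo $\pi^2\Q$, by \cite[Thm.~1.3]{NY99}.
\end{proof}

\end{document}
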